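\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\cF}{\mathcal F}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\title[Percolation below density $1/d$]{Bond percolation on $\Z^d$ below density $1/d$\\ and the infrared bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
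We prove that the critical probability $p_c(d)$ of Bernoulli bond percolation on $\Z^d$ satisfies $p_c(3)\le 0.3283$, and that $p_c(d)<1/d$ for every $d\ge3$. The previous upper bound in three dimensions was the threshold $0.3472\ldots$ of the triangular lattice. As a consequence, if the edges of $\Z^d$, $d\ge 3$, are colored independently and uniformly with $d$ colors, then every color percolates. These results come from two estimates for the Ising model. The first bounds its magnetization, on any graph of bounded degree, by a Bernoulli connection probability at a density strictly below the Fortuin--Kasteleyn value. To obtain it we explore a percolation cluster in an order that makes the magnetization a submartingale. The second is an infrared bound with an improved constant. It gives $\beta_c(d)\le\frac14\log(1+\frac{2g_d}{d-1})$, where $g_d$ is the Green function of simple random walk at the origin. For $d=3$ this lowers the Fr\"ohlich--Simon--Spencer bound from $0.2528$ to $0.2308$. All the arithmetic can be checked by hand.
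\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

\subsection{Background and motivation}\label{subsec:background}
In Bernoulli bond percolation on $\Z^d$, each nearest-neighbor edge is open with probability $p$, independently of the others. Let $\theta_d(p)$ be the probability that the open cluster of the origin is infinite, and let $p_c(d)=\inf\{p:\theta_d(p)>0\}$. We refer to \cite{Gri99} for the classical theory. The transition is now known to be continuous in every dimension $d\ge2$ (see \cite{KN24,WY26} and the references in the latter), but rigorous information on its location is scarce. One has $p_c(1)=1$, and $p_c(2)=\frac12$ by the theorems of Harris \cite{Har60} and Kesten \cite{Kes80}. At the other end, $p_c(d)\sim\frac1{2d}$ as $d\to\infty$ \cite{Kes90,HS90}, and the computer-assisted lace expansion of Fitzner and van der Hofstad \cite{FH17} gives accurate bounds from $d=11$ on.

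The two known values are both equal to $1/d$. This is the density at which a vertex has two open edges on average, and it is the threshold predicted by effective medium theory \cite{Kir73}. Simulations \cite{WZZGD13,MM18} show clearly that the equality stops at $d=2$, and that
\begin{equation}\label{eq:question}
p_c(d)<\frac1d\qquad\text{for all }d\ge3 .
\end{equation}
To our knowledge, \eqref{eq:question} has not been proved in any dimension $3\le d\le10$.

For the cubic lattice, the best upper bound we know of is
\[
p_c(3)\le 2\sin(\pi/18)=0.3472\ldots,
\]
due to Yu and Wierman \cite{YW21}. It is obtained by projecting $\Z^3$ onto the triangular lattice, whose threshold is known exactly \cite{Wie81}. This kind of comparison goes back to the work of Campanino and Russo \cite{CR85} on site percolation; see also \cite[Theorem~1]{BS96}. Gomes, Pereira and Sanchis \cite{GPS21} used related couplings in higher dimensions, and further bounds follow from the results of Cox and Durrett \cite{CD83} on oriented percolation. Much narrower intervals for $p_c(3)$ can be certified with high statistical confidence \cite{Bal14}, but these rest on simulation.

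Another source of upper bounds is the Ising model. If $\beta_c(d)$ is its critical inverse temperature, the comparison inequalities for the Fortuin--Kasteleyn representation give $p_c(d)\le1-e^{-2\beta_c(d)}$; see \cite{Gri06}. Bezuidenhout, Grimmett and Kesten \cite{BGK93} showed that this inequality is strict. In turn, the infrared bound of Fr\"ohlich, Simon and Spencer \cite{FSS76} gives $\beta_c(d)\le g_d/(2d)$, where $g_d$ is the expected number of visits of simple random walk on $\Z^d$ to its starting point. Together they yield
\begin{equation}\label{eq:old}
p_c(d)\le 1-e^{-g_d/d}.
\end{equation}
The right-hand side is about $0.397$ for $d=3$, and it exceeds $1/d$ for all $3\le d\le10$. In this article we improve both of the inequalities behind \eqref{eq:old}, by enough to prove \eqref{eq:question}.

\subsection{Main results}\label{subsec:results}
Our first result is for the cubic lattice.

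\begin{theorem}[Three dimensions]\label{thm:cubic}
We have $\theta_3(0.3283)>0$. In particular, $p_c(3)\le0.3283<\frac13$.
\end{theorem}

The second gives a closed formula in every dimension. For $d\ge3$, set
\begin{equation}\label{def:Bd}
B_d=\Big(1+\frac{2g_d}{d-1}\Big)^{1/2}.
\end{equation}

\begin{theorem}[All dimensions]\label{thm:alld}
For every $d\ge3$,
\begin{equation}\label{eq:alld}
p_c(d)\le\frac{1-B_d^{-1}}{1+B_d^{-2d}}\qquad\text{and}\qquad p_c(d)<\frac1d .
\end{equation}
\end{theorem}

Together with Kolmogorov's zero--one law, this has the following consequence, which fails for $d=2$ by \cite{Har60}.

\begin{corollary}[Coexistence of $d$ colors]
Let $d\ge3$, and give each edge of $\Z^d$ one of $d$ colors, uniformly and independently. Almost surely, there is an infinite monochromatic component of each color.
\end{corollary}

We next state the two estimates on the Ising model from which these results follow. Let $m_d(\beta)$ denote the spontaneous magnetization on $\Z^d$. For a finite graph $G$, let $\av{\,\cdot\,}_G^S$ denote expectation for the Ising model on $G$ with the spins of $S$ fixed to $+1$. The definitions are recalled in \S\ref{subsec:ising}.

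\begin{theorem}[Critical temperature of the Ising model]\label{thm:ising}
For $d\ge3$ and $\beta>0$,
\begin{equation}\label{eq:magn}
m_d(\beta)^2\ \ge\ 1-\frac{2g_d}{(d-1)(e^{4\beta}-1)} .
\end{equation}
Consequently $\beta_c(d)\le\frac14\log\big(1+\frac{2g_d}{d-1}\big)$.
\end{theorem}

\begin{theorem}[Connection probabilities dominate the magnetization]\label{thm:compare}
Let $G=(V,E)$ be a finite graph with degrees at most $\Delta$, and let $\beta>0$. If
\begin{equation}\label{eq:simple}
p\ \ge\ \frac{1-e^{-2\beta}}{1+e^{-2\Delta\beta}},
\end{equation}
then $\P_p[x\leftrightarrow S]\ge\av{\sigma_x}_G^S$ for all $x\in V$ and $S\subset V$.
\end{theorem}

Theorem~\ref{thm:compare} is a special case of Theorem~\ref{thm:general}, whose full strength is needed for $d=3$. Table~\ref{tab:summary} shows how our bounds compare with the earlier ones mentioned above. The bounds on $\beta_c$ are close to the numerical values. Those on $p_c$ remain well above them, and we obtain nothing for site percolation.

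\begin{table}[ht]
\centering
\begin{tabular}{c|ccc|ccc}
 & \multicolumn{3}{c|}{$p_c(d)$} & \multicolumn{3}{c}{$\beta_c(d)$}\\
$d$ & earlier & this paper & numerical & \cite{FSS76} & this paper & numerical\\ \hline
3 & 0.3473 & 0.3283 & 0.2488 & 0.2528 & 0.2308 & 0.2217\\
4 & 0.2665 & 0.2387 & 0.1601 & 0.1550 & 0.1506 & 0.1497\\
5 & 0.2065 & 0.1852 & 0.1182 & 0.1157 & 0.1141 & 0.1139\\
6 & 0.1699 & 0.1522 & 0.0942 & 0.0931 & 0.0924 & 0.0923
\end{tabular}
\medskip
\caption{Upper bounds and numerical estimates. The earlier bounds on $p_c$ are those of \cite{YW21} for $d=3$ and \eqref{eq:old} for $d\ge4$. The numerical estimates are from \cite{WZZGD13,MM18,FXL18,BP12}. See Remark~\ref{rmk:d4} for a further improvement when $d=4$.}\label{tab:summary}
\end{table}

\subsection{Proof outline}\label{subsec:outline}
The argument has three ingredients. Write $B=e^{2\beta}$.

\begin{itemize}[leftmargin=*]
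\item {\bf Magnetization along an exploration.} We reveal the Bernoulli cluster of $S$ step by step. At each stage we run an Ising model on the edges not yet examined, with the spins of the discovered vertices fixed to $+1$, and record the magnetization $M$ at $x$. At the start $M=\av{\sigma_x}_G^S$, and at the end $M=1_{\{x\leftrightarrow S\}}$. In one step we examine all the $k$ remaining edges between the discovered set and one outside vertex $v$. This step has nonnegative drift as soon as
\[
(1-p)^k\le\frac{1+r}{1+B^kr},
\]
where $r$ is the odds of $\{\sigma_v=+1\}$ once those $k$ edges are removed. With no information on $r$ one needs $p\ge1-B^{-1}$, which is the Fortuin--Kasteleyn value.

Following the conditional mean of a field along a cluster exploration is a known technique for level sets of the Gaussian free field (see, e.g., \cite{DW20}), where it produces a martingale. Proving survival through an auxiliary function with nonnegative drift is in the spirit of Holley and Liggett \cite{HL78}.

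\smallskip

\item {\bf Choosing the order of exploration.} We always take a vertex $v$ for which $k$ is largest. If $k$ is large, then $v$ has few other edges. If $k$ is small, then the discovered set exerts only a weak field on every vertex. In both cases a recursion of Bethe type keeps $r$ small.

\smallskip

\item {\bf Gaussian domination with a cosine kernel.} The usual proof of the infrared bound writes the Ising edge weight as a Gaussian function of $\sigma_x-\sigma_y$ and shifts its argument. Since $\sigma_x-\sigma_y\in\{0,\pm2\}$, many positive definite functions represent the same weight. We use $\cos(\alpha(\sigma_x-\sigma_y))$ with $\cos2\alpha=B^{-1}$. This produces an infrared bound whose constant involves the mean energy. The energy is in turn controlled by the infrared bound, so the estimate closes.
\end{itemize}

\smallskip

Section~\ref{sec:prelim} recalls the facts we use about the Ising model and the Green function. Section~\ref{sec:infrared} contains the infrared bound and the proof of Theorem~\ref{thm:ising}. In Section~\ref{sec:odds} we bound the odds of a spin. The exploration and its submartingale are constructed in Section~\ref{sec:exploration}, where we also prove Theorem~\ref{thm:compare}. Theorems~\ref{thm:cubic} and~\ref{thm:alld} are derived in Section~\ref{sec:threshold}.

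\smallskip

\noindent{\em Notations and conventions.} Graphs are simple and need not be connected. We write $\deg_G(v)$ for the degree of $v$ in $G$, and $G-e$ for $G$ with the edge $e$ removed. The law of bond percolation is $\P_p$, and $\{x\leftrightarrow S\}$ is the event that an open path, possibly of length zero, joins $x$ to $S$. The inverse temperature $\beta>0$ is usually implicit, and throughout
\begin{equation}\label{def:BF}
B=e^{2\beta},\qquad F(r)=\frac{Br+1}{r+B}\quad(r>0).
\end{equation}
The function $F$ is increasing and satisfies $F<B$. We will also use that
\begin{equation}\label{eq:decreasing}
r\mapsto\frac{1+r}{1+cr}\ \text{ is decreasing on $(0,\infty)$ for every $c>1$.}
\end{equation}

\section{Preliminaries}\label{sec:prelim}

\subsection{The Ising model}\label{subsec:ising}
Let $G=(V,E)$ be a finite graph. For $K\subset V$ and $n:V\to\{0,1,2,\ldots\}$, we consider the two probability measures on $\{-1,1\}^V$ given by
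\begin{align*}
\mu_G^K(\sigma)&\propto1_{\{\sigma\equiv1\text{ on }K\}}\exp\Big(\beta\sum_{\{y,z\}\in E}\sigma_y\sigma_z\Big),\\
\mu_{G,n}(\sigma)&\propto\exp\Big(\beta\sum_{\{y,z\}\in E}\sigma_y\sigma_z+\beta\sum_{z\in V}n(z)\sigma_z\Big).
\end{align*}
Their expectations are written $\av{\,\cdot\,}_G^K$ and $\av{\,\cdot\,}_{G,n}$. Directly from the definitions,
\begin{equation}\label{eq:restrict}
\text{\begin{minipage}{0.8\textwidth}
under $\mu_G^K$ the spins of $V\setminus K$ have law $\mu_{H,n}$, where $H$ is the subgraph induced on $V\setminus K$ and $n(z)$ is the number of edges between $z$ and $K$.
\end{minipage}}
\end{equation}
The only correlation inequalities we need are those of Griffiths; see \cite[Chapter~3]{FV17}. Under either measure, for all $y,z\in V$,
\begin{equation}\label{eq:griffiths}
\av{\sigma_y}\ge0\qquad\text{and}\qquad\av{\sigma_y\sigma_z}\ge\av{\sigma_y}\av{\sigma_z}.
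\end{equation}
Moreover,
\begin{equation}\label{eq:monotone}
\av{\sigma_y}_G^K\text{ and }\av{\sigma_y\sigma_z}_G^K\text{ are nondecreasing in $K$ and in the edge set of $G$.}
\end{equation}

Let $\Lambda_R$ be the subgraph of $\Z^d$ induced on $\{-R,\ldots,R\}^d$, and let $\partial\Lambda_R$ be the set of its vertices of sup-norm $R$. By \eqref{eq:restrict} and \eqref{eq:monotone}, the numbers $m_{d,R}(\beta)=\av{\sigma_0}_{\Lambda_R}^{\partial\Lambda_R}$ are nonincreasing in $R$. We set
\[
m_d(\beta)=\lim_{R\to\infty}m_{d,R}(\beta),\qquad\beta_c(d)=\inf\{\beta:m_d(\beta)>0\}.
\]

\subsection{The Green function at the origin}
For $\xi\in\R^d$, let $\varepsilon(\xi)=2\sum_{i=1}^d(1-\cos\xi_i)$. For $d\ge3$,
\begin{equation}\label{eq:green}
g_d=\int_{[-\pi,\pi]^d}\frac{2d}{\varepsilon(\xi)}\,\frac{d\xi}{(2\pi)^d}
=\int_0^\infty\Big(\int_{-\pi}^{\pi}e^{-s(1-\cos u)/d}\,\frac{du}{2\pi}\Big)^d\,ds .
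\end{equation}
For a positive random variable $Y$, Jensen's inequality shows that $\E[Y^{1/d}]^d$ is nonincreasing in $d$. Hence
\begin{equation}\label{eq:gmono}
g_{d+1}\le g_d\qquad(d\ge3).
\end{equation}
Watson \cite{Wat39} evaluated $g_3=1.516386\ldots$ in closed form. The next values are tabulated in \cite[\S5.9]{Fin03}, in terms of the return probability $1-1/g_d$. We use only the bounds
\begin{equation}\label{eq:gvalues}
g_3<1.5164,\quad g_4<1.2395,\quad g_5<1.1564,\quad g_6<1.1170,\quad g_7<1.0940 .
\end{equation}

\section{A sharper infrared bound}\label{sec:infrared}
Fix $d\ge3$ and an even integer $L\ge4$. In this section $\av{\,\cdot\,}$ refers to the Ising model on the torus $\T=(\Z/L\Z)^d$, with no field and no fixed spins. We orient every edge $e=(y,z)$ arbitrarily and write $\nabla_ef=f_z-f_y$. For $\xi\in\T^*=\frac{2\pi}L\T$, let
\[
\widehat\tau(\xi)=\sum_{y\in\T}e^{i\xi\cdot y}\av{\sigma_0\sigma_y}=\frac1{|\T|}\Big\langle\Big|\sum_{y\in\T}e^{i\xi\cdot y}\sigma_y\Big|^2\Big\rangle .
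\]

\begin{proposition}[Infrared bound]\label{prop:IR}
For every nonzero $\xi\in\T^*$,
\begin{equation}\label{eq:IR}
\widehat\tau(\xi)\le\frac{4d}{(d-1)(e^{4\beta}-1)}\cdot\frac1{\varepsilon(\xi)} .
\end{equation}
\end{proposition}

To prove it, let $\alpha\in(0,\pi/4)$ satisfy $\cos2\alpha=e^{-2\beta}$, and define
\[
Z(h)=\sum_{\sigma\in\{-1,1\}^\T}\ \prod_e\cos\big(\alpha\nabla_e\sigma+\nabla_eh\big),\qquad h\in\R^\T .
\]
Since $\cos(\alpha(\sigma_z-\sigma_y))=e^{\beta(\sigma_y\sigma_z-1)}$, the terms of $Z(0)$ are proportional to the Ising weights. For general $h$ the terms may be negative, which does no harm.

\begin{lemma}[Domination for the cosine kernel]\label{lem:domination}
For every $h\in\R^\T$ we have $|Z(h)|\le Z(0)$.
\end{lemma}

We first deduce the proposition from the lemma.

\begin{proof}[Proof of Proposition~\ref{prop:IR}]
Let $\kappa=\tan2\alpha$, so that $\kappa^2=e^{4\beta}-1$. As $\nabla_e\sigma\in\{0,\pm2\}$, we have $\tan(\alpha\nabla_e\sigma)=\frac\kappa2\nabla_e\sigma$. The addition formula for the cosine therefore gives, for $s\in\R$,
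\[
\frac{Z(sh)}{Z(0)}=\Big\langle\prod_e\Big(\cos(s\nabla_eh)-\frac\kappa2\,\nabla_e\sigma\,\sin(s\nabla_eh)\Big)\Big\rangle .
\]
Put $X_e=\frac\kappa2\nabla_e\sigma\,\nabla_eh$. The factor indexed by $e$ equals $1-sX_e-\frac{s^2}2(\nabla_eh)^2+O(s^3)$, and $\av{X_e}=0$ by spin-flip symmetry. Hence, as $s\to0$,
\[
\frac{Z(sh)}{Z(0)}=1+\frac{s^2}2\Big(\Big\langle\Big(\sum_eX_e\Big)^2\Big\rangle-\sum_e\av{X_e^2}-\sum_e(\nabla_eh)^2\Big)+O(s^3).
\]
By Lemma~\ref{lem:domination}, the coefficient of $s^2$ is at most zero. The quantity $D=\av{(\nabla_e\sigma)^2}$ does not depend on $e$, by the symmetries of the torus. Dividing by $\kappa^2/4$, we get
\begin{equation}\label{eq:second}
\Big\langle\Big|\sum_e\nabla_e\sigma\,\nabla_eh\Big|^2\Big\rangle\le A\sum_e|\nabla_eh|^2,\qquad\text{where }A=\frac4{\kappa^2}+D .
\end{equation}
Adding the inequalities for the real and imaginary parts extends \eqref{eq:second} to complex $h$. For $h_y=e^{i\xi\cdot y}$, summation by parts gives
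\[
\sum_e\nabla_e\sigma\,\nabla_eh=\varepsilon(\xi)\sum_ye^{i\xi\cdot y}\sigma_y,\qquad\sum_e|\nabla_eh|^2=\varepsilon(\xi)|\T| .
\]
Thus
\begin{equation}\label{eq:IRA}
\varepsilon(\xi)\,\widehat\tau(\xi)\le A\qquad\text{for all }\xi\in\T^*,
\end{equation}
the case $\xi=0$ being trivial.

It remains to bound $A$. The torus has $d|\T|$ edges, so Parseval's identity and \eqref{eq:IRA} yield
\[
d|\T|D=\Big\langle\sum_e(\nabla_e\sigma)^2\Big\rangle=\sum_{\xi\in\T^*}\varepsilon(\xi)\,\widehat\tau(\xi)\le|\T|A .
\]
Therefore $A\le4/\kappa^2+A/d$, that is, $A\le\frac{4d}{(d-1)\kappa^2}$. Inserting this into \eqref{eq:IRA} proves \eqref{eq:IR}.
\end{proof}

The lemma follows from the standard reflection argument for Gaussian domination; see \cite{DLS78,FILS78} or \cite[Chapter~10]{FV17}. We include it to make clear that positivity of the kernel as a function is not needed.

\begin{proof}[Proof of Lemma~\ref{lem:domination}]
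The function $|Z|$ is continuous and $2\pi$-periodic in each coordinate, so it attains a maximum $Z^*\ge Z(0)>0$. Let $N(h)$ be the number of edges $e$ with $\nabla_eh\ne0$. Among the maximizers choose one, $h$, with $N(h)$ minimal. If $N(h)=0$, then $Z^*=Z(0)$ and we are done.

Suppose instead that $\nabla_{e_0}h\ne0$ for some edge $e_0$. Let $\vartheta$ be the reflection of $\T$ in the hyperplane that bisects $e_0$. It exchanges two halves $\T^+$ and $\T^-$ of the torus. The edges between the halves, which include $e_0$, are exactly the edges $\{y,\vartheta y\}$ with $y\in Y$, where $Y$ is the union of the two boundary layers of $\T^+$.

Write $c_1=\cos$ and $c_2=\sin$. For $f\in\R^{\T^+}$ and $\iota\in\{1,2\}^Y$, define
\[
W_\iota(f)=\sum_{\sigma\in\{-1,1\}^{\T^+}}\ \prod_{e\subset\T^+}\cos\big(\alpha\nabla_e\sigma+\nabla_ef\big)\prod_{y\in Y}c_{\iota_y}(\alpha\sigma_y+f_y).
\]
Applying $\cos(a-b)=c_1(a)c_1(b)+c_2(a)c_2(b)$ on every edge between the halves, we obtain
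\begin{equation}\label{eq:bilinear}
Z(h)=\sum_\iota W_\iota\big(h|_{\T^+}\big)\,W_\iota\big((h\circ\vartheta)|_{\T^+}\big).
\end{equation}
Let $h^\pm$ be the $\vartheta$-invariant function that agrees with $h$ on $\T^\pm$. Formula \eqref{eq:bilinear}, applied to $h^\pm$, expresses $Z(h^\pm)$ as a sum of squares. The Cauchy--Schwarz inequality then gives
\[
(Z^*)^2=Z(h)^2\le Z(h^+)Z(h^-).
\]
Hence $h^+$ and $h^-$ are both maximizers. Their gradients vanish on all edges between the halves, and in particular on $e_0$, so $N(h^+)+N(h^-)\le2N(h)-2$. This contradicts the minimality of $N(h)$.
\end{proof}

The passage from the infrared bound to the magnetization is as in \cite{FSS76}.

\begin{proof}[Proof of Theorem~\ref{thm:ising}]
We have $|\T|^{-1}\sum_{\xi\in\T^*}\widehat\tau(\xi)=\av{\sigma_0^2}=1$. Since $d\ge3$, the Riemann sums $|\T|^{-1}\sum_{\xi\ne0}\varepsilon(\xi)^{-1}$ converge to $g_d/(2d)$ as $L\to\infty$; see \eqref{eq:green}. Proposition~\ref{prop:IR} therefore implies
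\begin{equation}\label{eq:LRO}
\liminf_{L\to\infty}\frac1{|\T|}\sum_{y\in\T}\av{\sigma_0\sigma_y}=\liminf_{L\to\infty}\frac{\widehat\tau(0)}{|\T|}\ge1-\frac{2g_d}{(d-1)(e^{4\beta}-1)} .
\end{equation}
Fix $R\ge1$ and let $L>4R+2$. For all but at most $(4R+1)^d$ vertices $y$, the boxes $\Lambda_R$ and $y+\Lambda_R$ are disjoint in $\T$. For such $y$, fixing the spins on both box boundaries to $+1$ makes $\sigma_0$ and $\sigma_y$ independent, each with mean $m_{d,R}(\beta)$. So $\av{\sigma_0\sigma_y}\le m_{d,R}(\beta)^2$ by \eqref{eq:monotone}. The left-hand side of \eqref{eq:LRO} is thus at most $m_{d,R}(\beta)^2$, and \eqref{eq:magn} follows on letting $R\to\infty$. The right-hand side of \eqref{eq:magn} is positive when $e^{4\beta}>1+\frac{2g_d}{d-1}$, which gives the bound on $\beta_c(d)$.
\end{proof}

\begin{remark}
The classical infrared bound is \eqref{eq:IRA} with $1/\beta$ in place of $A$. By \eqref{eq:monotone} we have $D\le2(1-\tanh\beta)$, and so $A\le2/\sinh2\beta<1/\beta$ at every temperature. Also, with $u=\frac1{2d}$, the expansion $g_d=1+u+3u^2+12u^3+O(u^4)$ turns the bound of Theorem~\ref{thm:ising} into
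\[
\beta_c(d)\le u+u^2+\tfrac73u^3+8u^4+O(u^5).
\]
These four terms agree with the series for $\beta_c(d)$ found by Fisher and Gaunt \cite{FG64}.
\end{remark}

\section{The odds of a spin in a bounded field}\label{sec:odds}
For a finite graph $H$, a field $n$ as in \S\ref{subsec:ising} and a vertex $v$, we call
\[
r_{H,n}(v)=\frac{\mu_{H,n}[\sigma_v=1]}{\mu_{H,n}[\sigma_v=-1]}=\frac{1+\av{\sigma_v}_{H,n}}{1-\av{\sigma_v}_{H,n}}
\]
the {\em odds} of $v$. The next lemma is a version, adapted to our constraints, of the classical fact that tree approximations overestimate ferromagnetic order (cf.~\cite{Fis67,Kri75}). Recall $B$ and $F$ from \eqref{def:BF}.

\begin{lemma}[Tree bound]\label{lem:odds}
Let $1\le k\le\Delta$ be integers, and let $\lambda\in[1,B]$ satisfy
\begin{equation}\label{eq:supersol}
F\big(B^k\lambda^{\Delta-1-k}\big)\le\lambda .
\end{equation}
Suppose that $n(z)\le k$ and $n(z)+\deg_H(z)\le\Delta$ for every vertex $z$ of $H$. Then, for every vertex $v$,
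\begin{equation}\label{eq:odds}
r_{H,n}(v)\le B^{n(v)}\lambda^{\deg_H(v)} .
\end{equation}
\end{lemma}

\begin{proof}
We use induction on the number of edges of $H$. If $v$ is isolated, then $r_{H,n}(v)=B^{n(v)}$. This covers the case where $H$ has no edges.

Otherwise let $e=\{v,z\}$ be an edge of $H$. Put $a=\av{\sigma_v}_{H-e,n}$, $b=\av{\sigma_z}_{H-e,n}$ and $t=\tanh\beta=\frac{B-1}{B+1}$. Since $e^{\beta\sigma_v\sigma_z}$ is proportional to $1+t\sigma_v\sigma_z$, the inequalities \eqref{eq:griffiths} give
\[
\av{\sigma_v}_{H,n}=\frac{a+tb}{1+t\av{\sigma_v\sigma_z}_{H-e,n}}\le\frac{a+tb}{1+tab} .
\]
In terms of odds, this reads
\begin{equation}\label{eq:addedge}
r_{H,n}(v)\le\frac{1+a}{1-a}\cdot\frac{1+tb}{1-tb}=r_{H-e,n}(v)\,F\big(r_{H-e,n}(z)\big).
\end{equation}
The pair $(H-e,n)$ satisfies the hypotheses of the lemma. By induction, $r_{H-e,n}(v)\le B^{n(v)}\lambda^{\deg_H(v)-1}$, and
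\[
r_{H-e,n}(z)\le B^{n(z)}\lambda^{\deg_H(z)-1}\le B^{n(z)}\lambda^{\Delta-1-n(z)}\le B^k\lambda^{\Delta-1-k}.
\]
Here the second inequality uses $\lambda\ge1$, and the third uses $\lambda\le B$ and $n(z)\le k$. As $F$ is increasing, \eqref{eq:supersol} shows that the last factor in \eqref{eq:addedge} is at most $\lambda$. This proves \eqref{eq:odds}.
\end{proof}

\section{Exploration of percolation clusters}\label{sec:exploration}
We now compare percolation with the Ising model. The comparison holds for the following values of $p$.

\begin{defn}\label{def:admissible}
Let $\beta>0$ and let $\Delta\ge1$ be an integer. We call $p\in[0,1]$ {\em $(\beta,\Delta)$-admissible} if for each $k\in\{1,\ldots,\Delta\}$ there is $\lambda_k\in[1,B]$ such that
\begin{equation}\label{eq:admissible}
F\big(B^k\lambda_k^{\Delta-1-k}\big)\le\lambda_k\qquad\text{and}\qquad(1-p)^k\le\frac{1+\lambda_k^{\Delta-k}}{1+B^k\lambda_k^{\Delta-k}} .
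\end{equation}
\end{defn}

\begin{theorem}[General comparison]\label{thm:general}
Let $G=(V,E)$ be a finite graph with degrees at most $\Delta$, and let $p$ be $(\beta,\Delta)$-admissible. Then
\[
\P_p[x\leftrightarrow S]\ge\av{\sigma_x}_G^S\qquad\text{for all $x\in V$ and $S\subset V$.}
\]
\end{theorem}

Let us first see that this contains Theorem~\ref{thm:compare}.

\begin{proof}[Proof of Theorem~\ref{thm:compare}]
Take $\lambda_k=B$ for every $k$. The first condition in \eqref{eq:admissible} holds because $F<B$. The assumption \eqref{eq:simple} says that $1-p\le(1+B^{\Delta-1})/(1+B^\Delta)$. By \eqref{eq:decreasing},
\[
(1-p)^k\le\Big(\frac{1+B^{\Delta-1}}{1+B^\Delta}\Big)^k\le\prod_{i=1}^k\frac{1+B^{\Delta-i}}{1+B^{\Delta-i+1}}=\frac{1+B^{\Delta-k}}{1+B^\Delta},
\]
which is the second condition.
\end{proof}

For the rest of this section, $G$, $p$, $x$ and $S$ are as in Theorem~\ref{thm:general}.

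\subsection{Exploration process}
We define a set $K_j\subset V$ of discovered vertices and a set $E_j\subset E$ of unexamined edges, starting from $K_0=S$ and $E_0=E$. Given $(K_j,E_j)$, for $z\notin K_j$ let $n_j(z)$ be the number of edges of $E_j$ between $z$ and $K_j$.

If $n_j$ vanishes on $V\setminus K_j$, the exploration has stopped, and we put $(K_{j+1},E_{j+1})=(K_j,E_j)$. Otherwise, let $v_j$ be a vertex at which $n_j$ is {\em maximal}, with ties broken by a fixed ordering of $V$, and let $k_j=n_j(v_j)$. We examine the $k_j$ edges of $E_j$ between $v_j$ and $K_j$, and remove them from $E_j$ to obtain $E_{j+1}$. We then set
\[
K_{j+1}=\begin{cases}K_j\cup\{v_j\}&\text{if at least one of these edges is open,}\\ K_j&\text{if all of them are closed.}\end{cases}
\]
In the second case the vertex $v_j$ may be chosen again later, through other edges. Let $\cF_j$ be the $\sigma$-algebra generated by the first $j$ steps.

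\begin{lemma}[Properties of the exploration]\label{lem:exploration}
The following hold.
\begin{enumerate}[label=\arabic*., ref=\arabic*]
\item\label{exp1} Given $\cF_j$, the edges of $E_j$ are open independently with probability $p$.
\item\label{exp2} The exploration has stopped by time $J=|E|$, and $K_J=\{z\in V:z\leftrightarrow S\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The edges examined at each step are chosen using only the states of edges examined earlier, which gives the first claim. Each step before the exploration stops removes at least one edge, so it has stopped by time $J$. By induction, every vertex of $K_j$ is connected to $S$, and every examined edge that is open has both endpoints in $K_j$. At time $J$ all edges between $K_J$ and its complement have been examined, so they are closed. This proves the second claim.
\end{proof}

\subsection{Exploration submartingale}
Let $G_j=(V,E_j)$, and define
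\[
M_j=\av{\sigma_x}_{G_j}^{K_j}.
\]
This is an $\cF_j$-measurable random variable.

\begin{proposition}[Submartingale property]\label{prop:submartingale}
For every $j\ge0$ we have $\E_p[M_{j+1}\mid\cF_j]\ge M_j$.
\end{proposition}

\begin{proof}
We may assume that the exploration has not stopped at time $j$. Write $v=v_j$ and $k=k_j$. These are $\cF_j$-measurable, and so is the graph $G_{j+1}$. Consider the measure $\nu=\mu_{G_{j+1}}^{K_j}$, and set
\[
r=\frac{\nu[\sigma_v=1]}{\nu[\sigma_v=-1]},\qquad u^\pm=\nu[\sigma_x\mid\sigma_v=\pm1],\qquad\gamma=u^+-u^-,
\]
where $\nu[\sigma_x\mid\cdot\,]$ denotes conditional expectation. The covariance of $\sigma_x$ and $\sigma_v$ under $\nu$ equals $2\gamma\,\nu[\sigma_v=1]\,\nu[\sigma_v=-1]$. Hence $\gamma\ge0$ by \eqref{eq:griffiths}.

We can express $M_j$ and both possible values of $M_{j+1}$ through these quantities. The $k$ edges of $E_j\setminus E_{j+1}$ join $v$ to spins that are fixed to $+1$. So $\mu_{G_j}^{K_j}$ has density proportional to $e^{k\beta\sigma_v}$ with respect to $\nu$. This density multiplies the odds of $v$ by $B^k$ and leaves the conditional laws given $\sigma_v$ unchanged. Thus
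\[
M_j=u^+-\frac{\gamma}{1+B^kr} .
\]
If one of the $k$ edges is open, then $\mu_{G_{j+1}}^{K_{j+1}}=\nu[\,\cdot\mid\sigma_v=1]$, and $M_{j+1}=u^+$. If all are closed, then $\mu_{G_{j+1}}^{K_{j+1}}=\nu$, and $M_{j+1}=u^+-\gamma/(1+r)$. By property~\ref{exp1} of Lemma~\ref{lem:exploration}, the second case has conditional probability $(1-p)^k$. Therefore
\begin{equation}\label{eq:drift}
\E_p[M_{j+1}\mid\cF_j]-M_j=\frac{\gamma}{1+r}\Big(\frac{1+r}{1+B^kr}-(1-p)^k\Big).
\end{equation}

It remains to bound $r$. By \eqref{eq:restrict}, $r=r_{H,n}(v)$, where $H$ is the subgraph of $G_{j+1}$ induced on $V\setminus K_j$, and where $n(v)=0$ and $n(z)=n_j(z)$ for $z\ne v$. We have $n(z)\le k$ for every $z$, because $v$ maximizes $n_j$. The degree bound on $G$ gives $n(z)+\deg_H(z)\le\Delta$ for every $z$, and also $\deg_H(v)\le\Delta-k$. So Lemma~\ref{lem:odds} applies with $\lambda=\lambda_k$, and it yields $r\le\lambda_k^{\Delta-k}$. By \eqref{eq:decreasing} and \eqref{eq:admissible},
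\[
\frac{1+r}{1+B^kr}\ge\frac{1+\lambda_k^{\Delta-k}}{1+B^k\lambda_k^{\Delta-k}}\ge(1-p)^k .
\]
The right-hand side of \eqref{eq:drift} is thus nonnegative.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
At time $J$, no edge of $G_J$ joins $K_J$ to its complement. The spins outside $K_J$ then form an Ising model without field, and so they have mean zero. By property~\ref{exp2} of Lemma~\ref{lem:exploration}, it follows that $M_J=1_{\{x\leftrightarrow S\}}$. Proposition~\ref{prop:submartingale} now gives
\[
\P_p[x\leftrightarrow S]=\E_p[M_J]\ge M_0=\av{\sigma_x}_G^S .\qedhere
\]
\end{proof}

\section{Upper bounds on the critical probability}\label{sec:threshold}
Theorems~\ref{thm:cubic} and~\ref{thm:alld} both follow from the next bound.

\begin{theorem}[Lower bound on the percolation probability]\label{thm:theta}
Let $d\ge3$, and suppose that $B=e^{2\beta}>B_d$. If $p$ is $(\beta,2d)$-admissible, then
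\[
\theta_d(p)\ge m_d(\beta)\ge\Big(1-\frac{B_d^2-1}{B^2-1}\Big)^{1/2}>0 .
\]
\end{theorem}

\begin{proof}
Apply Theorem~\ref{thm:general} with $G=\Lambda_R$, $S=\partial\Lambda_R$ and $x=0$. This gives $\P_p[0\leftrightarrow\partial\Lambda_R]\ge m_{d,R}(\beta)$, and the first inequality follows on letting $R\to\infty$. The second is \eqref{eq:magn}, rewritten using \eqref{def:Bd}.
\end{proof}

\subsection{The cubic lattice}

\begin{proof}[Proof of Theorem~\ref{thm:cubic}]
Choose $\beta$ so that $B=1.5864$. By \eqref{eq:gvalues},
\[
B^2=2.51666496>1+g_3=B_3^2 .
\]
By Theorem~\ref{thm:theta}, it suffices to show that $p=0.3283$ is $(\beta,6)$-admissible. We take
\[
\lambda_1=1.38,\qquad\lambda_2=1.412,\qquad\lambda_3=1.44,\qquad\lambda_4=\lambda_5=\lambda_6=B .
\]
The quantities that enter \eqref{eq:admissible} are as follows, rounded to six decimals. The column $B^k\lambda_k^{5-k}$ is not needed when $\lambda_k=B$, because $F<B$.
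\[
\begin{array}{c|ccc}
k&B^k\lambda_k^{5-k}&\lambda_k^{6-k}&B^k\lambda_k^{6-k}\\ \hline
1&5.753459&5.004900&\phantom{0}7.939774\\
2&7.084831&3.975015&10.003781\\
3&8.278718&2.985984&11.921354\\
4&&2.516665&15.939556\\
5&&1.586400&15.939556\\
6&&1.000000&15.939556
\end{array}
\]
With $1-p=0.6717$, they give the following bounds.
\[
\begin{array}{c|cc|cc}
k&F(B^k\lambda_k^{5-k})&\lambda_k&(1-p)^k&\dfrac{1+\lambda_k^{6-k}}{1+B^k\lambda_k^{6-k}}\\[2.5mm] \hline
1&<1.3798&1.38&=0.6717&>0.671705\\
2&<1.4115&1.412&<0.4512&>0.4521\\
3&<1.4327&1.44&<0.3031&>0.3084\\
4&<B&B&<0.2036&>0.2075\\
5&<B&B&<0.1368&>0.1526\\
6&<B&B&<0.0919&>0.1180
\end{array}
\]
Both conditions in \eqref{eq:admissible} hold in every row.
\end{proof}

\subsection{Higher dimensions}

\begin{proof}[Proof of Theorem~\ref{thm:alld}]
For $B>1$, let
\[
\bar p_d(B)=\frac{1-B^{-1}}{1+B^{-2d}} .
\]
This is continuous and increasing in $B$. We saw in the proof of Theorem~\ref{thm:compare} that $\bar p_d(e^{2\beta})$ is $(\beta,2d)$-admissible. Theorem~\ref{thm:theta} thus gives $p_c(d)\le\bar p_d(B)$ for every $B>B_d$. Letting $B\downarrow B_d$ proves the first inequality in \eqref{eq:alld}.

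We turn to the inequality $p_c(d)<1/d$. For $d=3$ it is contained in Theorem~\ref{thm:cubic}. By \eqref{eq:gvalues}, we have $B_4<1.3515$, $B_5<1.2563$ and $B_6<1.2029$. These give
\[
p_c(4)<0.2387<\tfrac14,\qquad p_c(5)<0.1852<\tfrac15,\qquad p_c(6)<0.1522<\tfrac16 .
\]
Now let $d\ge7$. The inequality $\bar p_d(B_d)<1/d$ is equivalent to
\begin{equation}\label{eq:last}
(d-1)(B_d-1)<1+B_d^{1-2d}.
\end{equation}
By \eqref{eq:gmono} and \eqref{eq:gvalues}, we have $g_d<1.094$, and hence $B_d<1.17$. The left-hand side of \eqref{eq:last} equals $2g_d/(B_d+1)$, which is less than $1.094$. On the other hand,
\[
B_d^{2d-1}=B_d\Big(1+\frac{2g_d}{d-1}\Big)^{d-1}\le B_d\,e^{2g_d}<1.17\,e^{2.188}<10.5,
\]
so the right-hand side of \eqref{eq:last} exceeds $1.095$. This completes the proof.
\end{proof}

\begin{remark}\label{rmk:d4}
Choosing $\lambda_k<B$ also improves the first bound in \eqref{eq:alld} when $d\ge4$. For instance, with $d=4$, $B=1.3515$ and
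\[
(\lambda_1,\ldots,\lambda_8)=(1.2,\ 1.225,\ 1.24,\ 1.25,\ 1.27,\ 1.27,\ 1.27,\ B),
\]
direct substitution shows that \eqref{eq:admissible} holds for $p=0.22$ and $\Delta=8$. Hence $p_c(4)\le0.22$.
\end{remark}

\end{document}
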